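\documentclass[preprint,aps,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Exact Semiclassical Back-Reaction in Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semiclassical Einstein equations for $N$ free scalar fields on compact regions of a 3+1 dimensional spacetime, with no symmetry assumed. We prove that the expansion in $N\hbar$ around a smooth classical solution exists to all orders, for any Hadamard state, and is determined by its initial data. We then prove that each such expansion is the Taylor series of a family of exact solutions, with smooth metrics and positive Hadamard states, on a time interval independent of $\hbar$. Only the massless conformally coupled field is excluded from this second result. The proof absorbs the remainder of the series into the two-point function, by showing that on a thin slab every conserved tensor is the stress-energy tensor of a smooth bilocal field. In spherical symmetry the slab need not be thin. For small $N\hbar$ this gives exact solutions, on any compact region of a Schwarzschild black hole, that lose mass at the Hawking rate.
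\end{abstract}
\maketitle

\section{Introduction}

The effect of quantum matter on a classical metric, and in particular the loss of mass that accompanies Hawking emission \cite{Hawking}, is usually described by
\begin{equation}
G_{\mu\nu}=8\pi G_N\langle T_{\mu\nu}\rangle .\label{sce}
\end{equation}
A solution consists of a spacetime and a state of the matter on that spacetime. The state must be positive, and it must have the Hadamard singularity so that the right-hand side is defined \cite{KayWald}. It is difficult to show that solutions exist. The singularity depends on all derivatives of the unknown metric, and the source is non-local and contains more derivatives than the Einstein tensor.

Lowe and Thorlacius \cite{LT} proposed to evolve the two-point function as a bilocal field and to solve \eqref{sce} by iteration in $N\hbar$, in the spirit of \cite{ParkerSimon}. They did not prove that the iteration can be continued, that it is compatible with positivity and the Hadamard condition, or that it approximates a solution. Ju\'arez-Aubry, Kay, Miramontes and Sudarsky \cite{JKMS} call an exact solution physical if it is smooth in $\hbar$ at $\hbar=0$. They made several conjectures about such solutions and left the existence of admissible initial data open.

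Existence theorems are known for homogeneous cosmologies \cite{Pinamonti,GS,MPS} and for static spacetimes \cite{Sanders,JAstatic}. Without symmetry, there are results for special two-point functions with $\langle T_{\mu\nu}\rangle\propto g_{\mu\nu}$ \cite{JAstealth} and for the equations linearized about flat space \cite{Galanda}. A recent survey is \cite{JAreview}. Four-dimensional evaporation has been treated to first order in $\hbar$ \cite{delRio} and numerically in anomaly-induced models \cite{LT26}.

In this paper we construct exact solutions of \eqref{sce} near a general classical solution. Theorem \ref{formal} establishes the expansion of \cite{LT} to all orders. Theorem \ref{exact}, our main result, shows that locally in time every such expansion is the Taylor series of exact solutions. Theorem \ref{spherical} removes the restriction to short times in spherical symmetry. The initial data of the exact solutions are prescribed to all orders in $\hbar$, and the construction adjusts them beyond all orders. We do not prove well-posedness for exactly prescribed data at fixed $\hbar$.

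The matter consists of $N$ real scalars obeying
\begin{equation}
P\phi=0,\qquad P=\Box-\mu,\qquad \mu=m^2+\xi R .
\end{equation}
A fixed number of them may have non-zero mean values, denoted collectively by $\phi$. All species have the same symmetrized connected two-point function $\hbar\omega(x,x')$. With $\epsilon=N\hbar$, equation \eqref{sce} says that the residual
\begin{equation}
\mathcal E_{\mu\nu}=\frac{G_{\mu\nu}}{8\pi G_N}-T^{cl}_{\mu\nu}[g,\phi]-\epsilon\,T^{ren}_{\mu\nu}[g,\omega]\label{residual}
\end{equation}
vanishes. Large $N$ justifies the neglect of metric fluctuations, but the mathematics applies to any $N\ge1$.

Correcting the metric by iteration loses derivatives at every step. We therefore use the metric only to make $\mathcal E$ smaller than any power of $\epsilon$. What remains is cancelled by changing $\omega$ at fixed metric, which is a linear problem with a positivity constraint. Solving for the state on a given geometry is also the approach of \cite{Sanders} in a highly symmetric setting.

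Section \ref{sec:classical} collects the classical input and section \ref{sec:expansion} constructs the expansion. Section \ref{sec:bilocal} solves the linear problem and deals with positivity. The exact solutions are obtained in section \ref{sec:exact}. Section \ref{sec:earlier} applies them to the Unruh vacuum and compares with the literature, and section \ref{sec:conclusions} concludes.

\section{Classical Background and Linearized Constraints}\label{sec:classical}

Let $(g_0,\phi_0)$ be a smooth classical solution on $M=[t_-,t_+]\times\Sigma$, with $t_-<0<t_+$ and $\Sigma$ connected. The slices $\Sigma_t$ are spacelike Cauchy surfaces and the shift vanishes. We assume $1-8\pi G_N\xi|\phi_0|^2>0$.

Fix an open set $\Omega\subset\Sigma_0$ with compact closure, and let $\mathcal O$ be its domain of dependence. We assume that either
\begin{itemize}
\item[(a)] $\overline\Omega\neq\Sigma_0$, or
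\item[(b)] $\Omega=\Sigma_0$ is closed and there are no Killing initial data, meaning that the adjoint of the linearized constraint map has trivial kernel.
\end{itemize}
Case (a) includes every bounded part of an asymptotically flat slice. The condition in (b) is the usual one for linearization stability \cite{FM,Moncrief}.

All metrics below are close to $g_0$ and equal to it outside a fixed compact set, so the $\Sigma_t$ remain Cauchy surfaces. Some steps need closed slices. If $\Sigma$ is not closed, we double a compact domain containing $\overline\Omega$ in its interior, and extend the metric and the cut-off scalars without changing them near $[t_-,t_+]\times\overline\Omega$. We call this closing up. No field equation is imposed on the added part.

Write $\mathcal D(h,\psi)$ for the linearization of the first two terms of \eqref{residual} under $\delta g=h$, $\delta\phi=\psi$.

\begin{lemma}\label{linear}
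Let $E_{\mu\nu}$ be smooth and symmetric on $M$, and conserved in $\mathcal O$. There is a smooth pair $(h,\psi)$, supported in a fixed compact set, that satisfies $\mathcal D(h,\psi)=E$ and the linearized Klein-Gordon equation in $\mathcal O$. Two solutions with the same linearized induced metric, extrinsic curvature and scalar Cauchy data on $\Omega$ differ in $\mathcal O$ by the Lie derivative along a vector field that vanishes on $\Omega$.
\end{lemma}

\begin{proof}
Close up if necessary. Rescaling the metric by $1-8\pi G_N\xi|\phi|^2$ gives Einstein gravity minimally coupled to a sigma model with a potential. In harmonic gauge its linearization is a system of linear wave equations. For a conserved source, the Bianchi identity propagates the gauge condition through $\mathcal O$ whenever the linearized constraints hold on $\Omega$. This standard reduction \cite{FM,CB} gives uniqueness, and gives existence once the constraints are solved.

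The adjoint of the linearized constraint map is overdetermined elliptic, so on a closed slice the range of the map is the orthogonal complement of a finite-dimensional kernel. An element of this kernel is determined by its value and first derivatives at one point \cite{FM,Moncrief}. The scalars add only lower-order terms to the equations responsible for these facts.

In case (b) the kernel is trivial. In case (a) its basis elements remain linearly independent on the complement of $\overline\Omega$. We can therefore change the source there so that it becomes orthogonal to the kernel. Finally, we cut off the solution outside a neighborhood of $\overline{\mathcal O}$.
\end{proof}

\section{Expansion to All Orders}\label{sec:expansion}

The bilocal initial data cannot be held fixed while the metric is corrected, because their singularity must follow the metric. We first set up a parametrization of states that does this automatically.

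\subsection{Families of Hadamard States}

A bisolution is a kernel annihilated by $P$ in each argument. A real symmetric bisolution $\omega$ defines a Gaussian state if
\begin{equation}
\omega(f,f)\ge0,\qquad 4\,\omega(f,f)\,\omega(f',f')\ge\Delta(f,f')^2\label{state}
\end{equation}
for all real test functions, where $\Delta$ is the commutator function \cite{KayWald}. It is enough to check this near one Cauchy surface. We write $W\ge0$ if $W(f,f)\ge0$ for all real $f$. Adding a symmetric bisolution $W\ge0$ preserves \eqref{state}.

Let $\sigma$ be half the squared geodesic distance, and let
\begin{equation}
\Gamma_n=\frac1{8\pi^2}\Big(\frac U\sigma+\sum_{j=0}^nV_j\,\sigma^j\log|\sigma|\Big)
\end{equation}
be the truncated Hadamard parametrix, with a principal value understood. The coefficients solve transport equations along geodesics, so they depend smoothly on any parameters in the metric. They are also symmetric in $x,x'$ \cite{Moretti}. It follows that $P_x\Gamma_n$ and $P_{x'}\Gamma_n$ are $C^{n-1}$, and that $\Gamma_{n'}-\Gamma_n$ is $C^n$ for $n'>n$, jointly with the parameters.

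Consider a smooth family of metrics $g_\lambda$, with finitely many parameters, and states $\omega_\lambda$ on them. We call the family of states \emph{smooth at} $\Sigma_t$ if it has two properties. It is jointly smooth in $(\lambda,x,x')$ near pairs of distinct points of $\Sigma_t$. Near coincident points of $\Sigma_t$, the difference $\omega_\lambda-\Gamma_n$ is jointly $C^n$ for every $n$. This is the Hadamard condition with parameters; a microlocal version appears in \cite{HW}.

\begin{lemma}\label{propagation}
A family of states that is smooth at one slice is smooth at every slice.
\end{lemma}

\begin{proof}
We add parameters to the argument of Fulling, Sweeny and Wald \cite{FSW}. By finite propagation speed, only a compact part of $\Sigma$ matters for any given pair of points. Choose a cutoff $\kappa$ on $\Sigma\times\Sigma$ that equals one near the diagonal and is supported close to it. In a sufficiently thin slab, $\Gamma_n$ is defined on the support of $\kappa$, and $d\kappa$ is supported on spacelike separated pairs. The thickness can be chosen independently of $n$ and of the slice.

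The function $\omega_\lambda-\kappa\Gamma_n$ then obeys a wave equation in each argument, with jointly $C^{n-1}$ sources and jointly $C^{n-2}$ Cauchy data. Solve first in $x$ and then in $x'$. Energy estimates for the differentiated equations, together with Sobolev embedding, show that the solution is jointly $C^{n-n_0}$ in the slab, with $n_0$ independent of $n$. Applying this with $n+n_0$ in place of $n$ gives the required regularity. Finitely many slabs cover $[t_-,t_+]$.
\end{proof}

We now use the deformation of \cite{FNW}, as is done for the linearized problem in \cite{Galanda}. Let $\chi(t)$ vanish near $t_-$ and equal one for $t\ge t_-/2$, and set
\begin{equation}
\tilde g=g_0+\chi\,(g-g_0).
\end{equation}
Given a Hadamard state $\omega^{in}$ on $g_0$, evolve it from $t_-$ to $\Sigma_0$ with the metric $\tilde g$. Then extend it from $\Sigma_0$ to all of $M$ with the metric $g$. We call the result the \emph{transferred} state. It satisfies \eqref{state}. By Lemma \ref{propagation}, transfer is a bijection between smooth families of states on $g_0$ and smooth families on $g_\lambda$.

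The tensor $T^{ren}$ is the coincidence limit of a second-order operator acting on $\omega-\Gamma_2$, plus local curvature terms \cite{BO,DF,LT}. We allow any fixed renormalization constants. This tensor is covariant and conserved, and it is smooth in the parameters for a smooth family of states. For a smooth symmetric bisolution $W$,
\begin{equation}
T^{ren}[g,\omega+W]=T^{ren}[g,\omega]+T[W],\label{affine}
\end{equation}
where $T[W]$ is the classical stress tensor with $\phi(x)\phi(x')$ replaced by $W$. Since $T^{cl}$ is conserved when $P\phi=0$, the residual $\mathcal E$ is conserved for any metric.

\subsection{Asymptotic Solutions}

Let $(g_\epsilon,\phi_\epsilon,\omega_\epsilon)$, $\epsilon\ge0$, be a smooth family of metrics, Klein-Gordon solutions and Hadamard states that starts from $(g_0,\phi_0)$. We call it an \emph{asymptotic solution} if $\mathcal E$ vanishes in $\mathcal O$ to all orders in $\epsilon$. Its initial data are the induced metric, extrinsic curvature and scalar Cauchy data on $\Omega$, together with the Cauchy data of $\omega_\epsilon$ on $\Omega\times\Omega$. The last of these correspond to the bilocal collective fields of \cite{LT}.

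\begin{theorem}\label{formal}
For every smooth family of Hadamard states $\omega^{in}_\epsilon$ on $g_0$, there is an asymptotic solution whose state is the transfer of $\omega^{in}_\epsilon$. If the initial data of two asymptotic solutions have the same Taylor series in $\epsilon$, then so do the solutions in $\mathcal O$, up to a formal diffeomorphism.
\end{theorem}

\begin{proof}
Take as unknowns the metric and the values of $\phi,\partial_t\phi$ on $\Sigma_0$. Define $\phi$ by solving $P\phi=0$ exactly, and define $\omega$ by transfer. Shift the unknowns by $\lambda(h,\psi)$, where $(h,\psi)$ may depend smoothly on $\epsilon$. By Lemma \ref{propagation} the residual is smooth in both parameters, so
\begin{equation}
\mathcal E(\epsilon,\lambda)=\mathcal E(\epsilon,0)+\lambda\,\mathcal F(\epsilon,\lambda)\label{twoparameter}
\end{equation}
with $\mathcal F$ smooth. The quantum term in \eqref{residual} carries a factor of $\epsilon$. For a pair supplied by Lemma \ref{linear} we therefore have $\mathcal F(0,0)=\mathcal D(h,\psi)$ in $\mathcal O$.

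Suppose that $\mathcal E=\epsilon^nE_n+O(\epsilon^{n+1})$ in $\mathcal O$, as holds with $n=1$ for the classical solution. Conservation of $\mathcal E$ implies that $E_n$ is conserved in $\mathcal O$ with respect to $g_0$. Solve $\mathcal D(h,\psi)=-E_n$ and set $\lambda=\epsilon^n$. By \eqref{twoparameter} the new residual is $O(\epsilon^{n+1})$.

Induction gives a power series for the unknowns, and Borel's lemma gives a smooth family with that Taylor series. For each $n$, this family differs from a partial sum by $\epsilon^{n+1}$ times a smooth family. Equation \eqref{twoparameter} then shows that its residual vanishes to all orders.

For uniqueness, suppose the two metrics and mean fields agree below order $n\ge1$. The lowest non-zero Taylor coefficient of $\omega-\omega'$ below order $n$ would be a distributional bisolution on $g_0$ with zero data on $\Omega\times\Omega$. Hence the states agree below order $n$ in $\mathcal O\times\mathcal O$. The same is true of the parametrices, so the two terms $\epsilon T^{ren}$ agree through order $n$.

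The order $n$ difference of $(g,\phi)$ thus solves the homogeneous linearized equations with zero data. By Lemma \ref{linear} it is removed by the flow of $\epsilon^n$ times a vector field vanishing on $\Omega$. This flow leaves the initial data unchanged, and the induction continues.
\end{proof}

At each order, any solution of the linearized constraints with source $-E_n$ may be used. The freedom in the gravitational data is therefore that of classical general relativity.

\section{Bilocal Fields with Prescribed Stress-Energy Tensor}\label{sec:bilocal}

In this section $\Sigma$ is closed, $M_\tau=[-\tau,\tau]\times\Sigma$, and $g_\epsilon$ is any smooth family of metrics starting from $g_0$, with $0\le\epsilon\le\epsilon_0$. The Einstein equations play no role. We suppress the label $\epsilon$, and smoothness always includes smoothness in $\epsilon$.

\subsection{Coincidence Limits}

For a smooth real bisolution $W$, not necessarily symmetric, define
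\begin{equation}
\Phi=[W],\qquad J_\mu=[\nabla'_\mu W],\qquad H_{\mu\nu}=[\nabla'_\mu\nabla'_\nu W].
\end{equation}
Brackets denote restriction to $x=x'$, and $H^\circ$ will denote the trace-free part of $H$. The Leibniz rule and the two wave equations give
\begin{equation}
\begin{gathered}
H^\mu{}_\mu=\mu\Phi,\qquad \Box\Phi=2\nabla^\mu J_\mu,\\
\Box J_\nu+R_\nu{}^\rho J_\rho+\Phi\nabla_\nu\mu=2\nabla^\rho H_{\rho\nu}.
\end{gathered}\label{identities}
\end{equation}
To check the last relation, take $W=w(x)v(x')$. Then $\Box J_\nu-2\nabla^\rho H_{\rho\nu}=\mu J_\nu-w\Box\nabla_\nu v$, and $\Box\nabla_\nu v=\nabla_\nu(\mu v)+R_\nu{}^\rho\nabla_\rho v$. The computation for general $W$ is identical.

Once $H^\circ$ is given, \eqref{identities} is a system of wave equations for $(\Phi,J)$ with diagonal principal part. Thus $H^\circ$ and the Cauchy data of $(\Phi,J)$ determine all three fields.

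We define $T[W]$ to be the stress tensor of the symmetric part of $W$. Using $[\nabla_\mu\nabla'_\nu W]=\nabla_\mu J_\nu-H_{\mu\nu}$, we find that when $J=\frac12d\Phi$,
\begin{equation}
T_{\mu\nu}[W]=\mathcal A_{\mu\nu}\Phi-H_{\mu\nu},\qquad
\mathcal A_{\mu\nu}=(\tfrac12-\xi)\nabla_\mu\nabla_\nu+(\xi-\tfrac14)g_{\mu\nu}\Box+\xi R_{\mu\nu}.\label{stress}
\end{equation}
For symmetric $W$, these relations are the state-dependent parts of formulas in \cite{BO,DF}. We will show that there are no further relations.

\subsection{Waves Adapted to Null Foliations}

A quadratic form that vanishes on the light cone is a multiple of the metric. At each point there are consequently nine null covectors whose squares form a basis of the trace-free symmetric tensors. Extend them locally to solutions of $\nabla^\mu\theta\nabla_\mu\theta=0$ that increase toward the future. Cover $\Sigma_0$ by finitely many such patches and use a partition of unity.

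For small $\tau$ we obtain finitely many optical functions $\theta_A$ on sets $[-\tau,\tau]\times\overline{B'_A}$, such that every trace-free symmetric tensor on $M_\tau$ can be written as
\begin{equation}
X=\sum_A(\Pi_AX)\,d\theta_A\otimes d\theta_A .\label{decomposition}
\end{equation}
Here $\Pi_A$ is a smooth pointwise linear functional, supported over an open set $B_A\Subset B'_A$. Finite families of null phases are also used in work on Burnett's conjecture \cite{Touati} and on Lorentzian inverse problems \cite{ORS}.

We fix $\tau$ so that $[-3\tau,3\tau]\subset[t_-,t_+]$ and the following hold for $g_0$, with room to spare:
\begin{itemize}
\item[(i)] The decomposition \eqref{decomposition} is valid on $M_\tau$.
\item[(ii)] No chain of four causal segments in $M_\tau$ joins a point over $\overline{B_A}$ to a point over the boundary of $B'_A$.
\item[(iii)] The causal diamond of any two points with $|t|\le3\tau$ lies in a convex normal neighborhood.
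\end{itemize}
The value of $\tau$ depends only on $g_0$. The conditions persist for $g_\epsilon$ when $\epsilon_0$ is small, with $\theta_A$ and $\Pi_A$ smooth in $\epsilon$. Condition (ii) keeps the supports of the functions below inside the domain of $\theta_A$, so we may extend them by zero.

Drop the index $A$ for the moment, and let $s$ run over a compact interval $[s_0,s_1]$ containing the range of $\theta$. The operator
\begin{equation}
\mathcal L=2\nabla^\mu\theta\,\nabla_\mu+\Box\theta
\end{equation}
differentiates along the generators of the null surfaces $\theta=s$. Let $\mathsf G_+$ and $\mathsf G_-$ invert $P$ with zero Cauchy data at $t=-\tau$ and $t=\tau$, respectively.

\begin{lemma}\label{waves}
There is a smooth family of solutions $v_s$ with $v_s=0$ and $dv_s=a\,d\theta$ on $\theta=s$, where $a(x)\ne0$ over $\overline B$.

Let $f$ be smooth, supported over $\overline B$, and vanishing to infinite order on $\Sigma_{-\tau}$. There is a smooth family of solutions $w_s$ with $w_s=f$ on $\theta=s$, which vanish to infinite order on $\Sigma_{-\tau}\cap\{\theta\ge s\}$. For every smooth function $\varphi$,
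\begin{equation}
\int_{s_0}^{\theta(x)}\varphi(s)\,w_s(x)\,ds=\mathsf G_+\big(\varphi(\theta)\,\mathcal Lf\big)(x).\label{retarded}
\end{equation}
\end{lemma}

\begin{proof}
We follow Rendall's treatment of characteristic data \cite{Rendall}. The series $\sum_n(\theta-s)^na_n(x)/n!$ is formally annihilated by $P$ if
\begin{equation}
\mathcal La_{n+1}=-Pa_n,\qquad n\ge0 .
\end{equation}
For $w_s$, take $a_0=f$ and give the other $a_n$ zero values on $\Sigma_{-\tau}$. For $v_s$, take $a_0=0$ and give the $a_n$ with $n\ge2$ zero initial values. The initial value of $a_1=a$ is a cutoff equal to one on all generators that pass over $\overline B$. Since $\mathcal La=0$, the function $a$ has no zeros on those generators.

In either case let $b(x,s)$ be a Borel sum, obtained by multiplying the terms by cutoffs in $\theta-s$. Then $Pb$ vanishes to infinite order at $\theta=s$, so its restrictions $q_+$ to $\theta>s$ and $q_-$ to $\theta<s$ extend smoothly by zero. The function
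\begin{equation}
b-\mathsf G_+q_+-\mathsf G_-q_-
\end{equation}
is a smooth exact solution. Because $\theta$ is non-decreasing along future causal curves, the two corrections are supported in $\theta\ge s$ and $\theta\le s$, respectively. They therefore vanish to infinite order at $\theta=s$. In the case of $w_s$, both $b$ and $\mathsf G_+q_+$ vanish to infinite order on $\Sigma_{-\tau}$.

Let $z$ be the left-hand side of \eqref{retarded}. It has zero Cauchy data on $\Sigma_{-\tau}$. Differentiating twice, and using that $\nabla\theta$ is tangent to $\theta=s$, gives
\[
Pz=\nabla^\mu\big(\varphi(\theta)f\,\nabla_\mu\theta\big)+\varphi(\theta)\nabla^\mu\theta\,\nabla_\mu f=\varphi(\theta)\,\mathcal Lf .\qedhere
\]
\end{proof}

\subsection{Volterra Equation}

\begin{proposition}\label{onto}
Every smooth triple $(\Phi_*,J_*,H_*)$ that satisfies \eqref{identities} on $M_\tau$, with $H_*$ symmetric, comes from a smooth bisolution. If $(\xi,m)\ne(\frac16,0)$, every smooth conserved symmetric tensor $S$ on $M_\tau$ equals $T[W]$ for a smooth real symmetric bisolution $W$.
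\end{proposition}

\begin{proof}
In the Appendix we construct a bisolution that reproduces the Cauchy data of $(\Phi_*,J_*)$, and all derivatives of $H^\circ_*$, on $\Sigma_{-\tau}$. After subtracting it, we may assume that these all vanish.

Let $X$ be a trace-free symmetric tensor that vanishes to infinite order on $\Sigma_{-\tau}$. Apply Lemma \ref{waves} with $f_A=\Pi_AX/a_A$, and set
\begin{equation}
W(x,x')=\sum_A\int_{s_0}^{\theta_A(x')}w_{A,s}(x)\,v_{A,s}(x')\,ds .\label{ansatz}
\end{equation}
This is smooth and is a solution in $x$. Since $v_{A,s}$ vanishes at the upper limit, the first derivative in $x'$ produces no boundary term. The second derivative produces
\[
\sum_Aw_{A,\theta_A(x')}(x)\,\big(a_A\,d\theta_A\otimes d\theta_A\big)(x'),
\]
which is trace-free. Hence $W$ is also a solution in $x'$. Its fields $\Phi$ and $J$ have zero Cauchy data on $\Sigma_{-\tau}$. By \eqref{decomposition},
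\begin{equation}
H^\circ=X+\sum_A\int_{s_0}^{\theta_A}w_{A,s}\,(\nabla\nabla v_{A,s})^\circ\,ds .
\end{equation}

Extend $(\nabla\nabla v_{A,s})^\circ$ to a smooth periodic function of $s$, and write it as $\sum_nC_{A,n}(x)e^{i\nu ns}$. The coefficients do not depend on $X$, and they decrease faster than any power of $n$ in every $C^k$ norm. Equation \eqref{retarded} gives
\begin{equation}
H^\circ=X+\mathcal KX,\qquad
\mathcal KX=\sum_{A,n}C_{A,n}\,\mathsf G_+\Big(e^{i\nu n\theta_A}\,\mathcal L_A\frac{\Pi_AX}{a_A}\Big).\label{volterra}
\end{equation}

The derivative lost by $\mathcal L_A$ is regained by $\mathsf G_+$. To make this precise, for $k\ge1$ let $\|X\|_k(t)$ be the supremum over $\epsilon$ of
\[
\sum_{j+|\alpha|\le k,\ j<k}\|\partial_\epsilon^j\partial_x^\alpha X\|_{L^2(\Sigma_t)},
\]
where $\partial_x$ includes time derivatives. Differentiate $Pz=e^{i\nu n\theta}\mathcal Lf$ at most $k-1$ times in $(\epsilon,x)$, and apply the energy inequality. The commutator terms are bounded by $\|z\|_k$, and all initial values vanish. Gronwall's inequality then gives
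\[
\|z\|_k(t)\le c_k\langle n\rangle^{k}\int_{-\tau}^t\|f\|_k(t')\,dt',\qquad\langle n\rangle=1+|n| .
\]
Summing over $A$ and $n$, we obtain
\begin{equation}
\|\mathcal KX\|_k(t)\le c'_k\int_{-\tau}^t\|X\|_k(t')\,dt' .
\end{equation}

It follows that $\sup_t\|\mathcal K^pX\|_k\le(2\tau c'_k)^p\sup_t\|X\|_k/p!$. The series $X=\sum_p(-\mathcal K)^pH^\circ_*$ therefore converges in every one of these norms. Its sum is real and smooth, vanishes to infinite order on $\Sigma_{-\tau}$, and gives $H^\circ=H_*^\circ$. Uniqueness for the system \eqref{identities} gives $\Phi=\Phi_*$ and $J=J_*$. This proves the first statement.

For the second, solve
\begin{equation}
(3\xi-\tfrac12)\Box\Phi_*-m^2\Phi_*=S^\mu{}_\mu .\label{trace}
\end{equation}
This is a wave equation if $\xi\neq\frac16$, and is algebraic if $\xi=\frac16$ and $m\ne0$. Put $J_*=\frac12d\Phi_*$ and $H_*=\mathcal A\Phi_*-S$. The first relation in \eqref{identities} is \eqref{trace}, and the second is immediate. Since $S$ is conserved, both sides of the third equal
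\[
\tfrac12\nabla_\nu\Box\Phi_*+R_\nu{}^\rho\nabla_\rho\Phi_*+\xi\Phi_*\nabla_\nu R .
\]
The triple thus comes from a bisolution. By \eqref{stress}, its symmetric part has stress tensor $S$.
\end{proof}

\subsection{Positivity}\label{sec:positivity}

The bisolution just constructed need not be positive. To repair this we introduce a bath of incoherent waves. We need its two-point function to dominate smooth kernels at high frequency, while its stress tensor stays bounded in every $C^k$ norm.

Choose a smooth real function $\rho(t)$, supported in $(-3\tau,-2\tau)$ and equal to one on a subinterval $I$. Let $\nu=2\pi/\tau$, let $dy$ be a fixed smooth volume element on $\Sigma$, and let $G_{ret}$ be the retarded Green function. For $n\in\mathbb Z$ and $x,x'\in M_\tau$, define
\begin{equation}
\begin{gathered}
u_{n,y}(x)=\int dt\,\rho(t)\,e^{i\nu nt}\,G_{ret}(x;t,y),\\
Q_n(x,x')=\mathrm{Re}\int_\Sigma dy\,u_{n,y}(x)\,\overline{u_{n,y}(x')}.
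\end{gathered}\label{bath}
\end{equation}
Each $Q_n$ is a real symmetric bisolution, and $Q_n\ge0$.

\begin{lemma}\label{bathlemma}
For every $k$,
\begin{equation}
\|Q_n\|_{C^k}\le c_k\langle n\rangle^k,\qquad\|T[Q_n]\|_{C^k}\le c_k\langle n\rangle^2 .\label{bathbounds}
\end{equation}
For any set of real symmetric bisolutions that is bounded in every $C^k$ norm, there is a rapidly decreasing sequence $\eta_n\ge0$ such that $\pm W\le\sum_n\eta_nQ_n$ for all $W$ in the set.
\end{lemma}

\begin{proof}
In a convex normal neighborhood, $G_{ret}$ is a smooth multiple of $\delta(\sigma)$ plus a tail that is smooth up to the cone \cite{Friedlander}. It is constructed from transport equations and linear wave equations, so these coefficients are also smooth in $\epsilon$. The timelike segment $\mathrm{supp}\,\rho\times\{y\}$ meets the past light cone of $x$ at most once. Any intersection is transverse and lies away from the vertex.

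Near a triple $(\epsilon,x,y)$ with an intersection, its time $\vartheta$ is a smooth function, and $G_{ret}=\alpha\,\delta(t-\vartheta)+\beta\,\mathbf 1_{t<\vartheta}$ with $\alpha,\beta$ smooth. Therefore
\begin{equation}
u_{n,y}=e^{i\nu n\vartheta}\Big(\rho(\vartheta)\,\alpha+\int_{-\infty}^0dt'\,e^{i\nu nt'}(\rho\beta)(\vartheta+t')\Big).
\end{equation}
Every derivative of the bracket is bounded uniformly in $n$. Near a triple with no intersection, the same is true of $u_{n,y}$ itself. Compactness now gives the first bound. The tensor $T[u\otimes\bar u]$ contains two derivatives, which produce at most two powers of $n$. The phases then cancel at $x=x'$, so further derivatives cost nothing. This gives the second bound.

For the last statement, extend $W$ to $t\ge-3\tau$ by the wave equation. Let $\chi(t)$ rise from zero to one inside $I$. On $M_\tau\times M_\tau$ we have
\[
W=(G_{ret}\otimes G_{ret})\,P_xP_{x'}\big(\chi(t)\chi(t')W\big).
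\]
The source is smooth and supported where $t,t'\in I$. Include the volume densities in it, and expand it in the functions $e^{i\nu(nt-n't')}$, with coefficients $c_{nn'}(y,y')$. Their $L^2$ norms decrease rapidly in $(n,n')$, uniformly in $\epsilon$ and over the bounded set. Multiplying the source by $\rho(t)\rho(t')$ does not change it, so
\[
W(f,f)=\sum_{n,n'}\int dy\,dy'\,c_{nn'}(y,y')\,u_{n,y}(f)\,\overline{u_{n',y'}(f)} .
\]
The Cauchy-Schwarz inequality gives
\[
|W(f,f)|\le\tfrac12\sum_{n,n'}\|c_{nn'}\|\big(Q_n(f,f)+Q_{n'}(f,f)\big).
\]
Take $\eta_n$ to be the supremum of $\frac12\sum_{n'}(\|c_{nn'}\|+\|c_{n'n}\|)$ over $\epsilon$ and $W$.
\end{proof}

By \eqref{bathbounds}, the series
\begin{equation}
\Theta=\sum_n\langle n\rangle^{-5}\,T[Q_n]\label{theta}
\end{equation}
defines a smooth conserved tensor. The corresponding sum of the $Q_n$ need not be smooth, and adding it to a state could spoil the Hadamard property. The next result replaces it by a smooth kernel with the same stress tensor.

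\begin{proposition}\label{positive}
Let $(\xi,m)\ne(\frac16,0)$, and let $Y$ be a smooth conserved symmetric tensor on $M_\tau$. There are smooth real symmetric bisolutions $W_+,W_Y$ and a number $\lambda_0>0$, independent of $\epsilon$, such that
\begin{equation}
T[W_+]=\Theta,\qquad T[W_Y]=Y,\qquad W_++\lambda W_Y\ge0\quad\text{for }|\lambda|\le\lambda_0 .
\end{equation}
\end{proposition}

\begin{proof}
Smooth families of real symmetric bisolutions form a Fr\'echet space, as do smooth families of conserved symmetric tensors. By Proposition \ref{onto}, $T$ is a continuous surjection from the first space to the second. The open mapping theorem implies that sequences tending to zero lift to sequences tending to zero. By \eqref{bathbounds}, we can therefore choose a bounded sequence $R_n$ with
\[
T[R_n]=\langle n\rangle^{-3}\,T[Q_n].
\]
Choose also $W_Y$ with $T[W_Y]=Y$. Lemma \ref{bathlemma} provides a smooth kernel $D=\sum_n\eta_nQ_n$ such that $\pm W_Y\le D$ and $\pm R_n\le D$ for all $n$.

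Pick $\lambda_0>0$ with $2\lambda_0\eta_n\le\langle n\rangle^{-5}$ for all $n$. Then pick $n_1$ with $\sum_{|n|>n_1}\langle n\rangle^{-2}\le\lambda_0$. Set $b_n=\langle n\rangle^{-5}$ for $|n|\le n_1$ and $b_n=2\lambda_0\eta_n$ otherwise, and define
\begin{equation}
W_+=\sum_nb_nQ_n+\sum_{|n|>n_1}\big(\langle n\rangle^{-5}-b_n\big)\langle n\rangle^3R_n .
\end{equation}
The $b_n$ decrease rapidly, and the coefficient of $R_n$ lies between $0$ and $\langle n\rangle^{-2}$. Both sums thus converge in every $C^k$ norm, and $T[W_+]=\Theta$. The first sum is at least $2\lambda_0D$ and the second is at least $-\lambda_0D$. Hence $W_+\ge\lambda_0D$, which proves the claim.
\end{proof}

\section{Exact Solutions}\label{sec:exact}

\subsection{General Spacetimes}

We now correct the metric as though a bath of strength $\delta(\epsilon)$ were present. The strength is chosen smaller than any power of $\epsilon$, but much larger than the remainder of the series.

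\begin{theorem}\label{exact}
Assume the setting of section \ref{sec:classical}, with $(\xi,m)\ne(\frac16,0)$. There is a time $\tau>0$, depending only on $g_0$ and $\Omega$, with the following property. For every asymptotic solution and every compact set $K\subset\mathcal O\cap\{|t|\le\tau\}$, there are $\epsilon_0>0$ and a smooth family of metrics, Klein-Gordon solutions and Gaussian Hadamard states that has the same Taylor series in $\epsilon$ and satisfies \eqref{sce} exactly on $K$ for $0\le\epsilon\le\epsilon_0$.
\end{theorem}

In case (b), $K$ may be the whole slab $M_\tau$.

\begin{proof}
Choose $\tau$ as in section \ref{sec:bilocal}. If $\Sigma$ is not closed, the constructions of that section are performed after closing up, while the quantum states stay on the original spacetime. Let $\zeta$ have compact support in $\mathcal O$ and equal one near all causal curves joining $K$ to $\Sigma_0$. The latter property persists under small changes of the metric.

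Write the states of the asymptotic solution as transfers of a family $\omega_\epsilon^{in}$. Let $\Theta_0$ be the tensor \eqref{theta} for $g_0$. Use Lemma \ref{linear} on the slab $|t|\le\tau$ to solve $\mathcal D(h,\psi)=\Theta_0$, and extend $(h,\psi)$ smoothly to $M$. Shift the asymptotic solution by $\lambda(h,\psi)$, as in \eqref{twoparameter}. Then $\zeta\mathcal E(\epsilon,0)$ vanishes to all orders in $\epsilon$, and $\zeta\mathcal F(0,0)=\zeta\Theta_0$ on $M_\tau$.

The Appendix provides a smooth function $\delta(\epsilon)$, positive for $\epsilon>0$, such that both $\delta$ and $\zeta\mathcal E(\epsilon,0)/\delta$ are smooth and vanish to all orders at $\epsilon=0$. Set $\lambda=\delta(\epsilon)$. This fixes $g_\epsilon$, $\phi_\epsilon$ and a transferred state $\hat\omega_\epsilon$, without changing any Taylor coefficient. Let $\Theta_\epsilon$ be \eqref{theta} for this family of metrics. By \eqref{twoparameter}, the tensor $\zeta(\mathcal E/\delta-\Theta_\epsilon)$ is smooth and vanishes at $\epsilon=0$. Hence
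\begin{equation}
\zeta\,\mathcal E=\delta\,(\zeta\,\Theta_\epsilon+\epsilon\,Y')\label{remainder}
\end{equation}
on $M_\tau$, with $Y'$ smooth.

The tensor $Y'$ is conserved in the interior of the set where $\zeta=1$. To make it conserved everywhere, set
\begin{equation}
\begin{gathered}
Y_{\mu\nu}=Y'_{\mu\nu}+\nabla_\mu Z_\nu+\nabla_\nu Z_\mu-g_{\mu\nu}\nabla^\rho Z_\rho,\\
\Box Z_\nu+R_\nu{}^\rho Z_\rho=-\nabla^\rho Y'_{\rho\nu},
\end{gathered}
\end{equation}
with zero Cauchy data for $Z$ on $\Sigma_0$. By finite propagation speed, $Y=Y'$ near $K$.

Apply Proposition \ref{positive} to $Y$, reduce $\epsilon_0$ so that $\epsilon_0\le\lambda_0$, and define
\begin{equation}
\omega_\epsilon=\hat\omega_\epsilon+\frac{\delta(\epsilon)}{\epsilon}\,\big(W_++\epsilon W_Y\big).\label{final}
\end{equation}
If we have closed up, the added kernel must first be moved back to $M$. To do so, multiply its Cauchy data on $\Sigma_0\times\Sigma_0$ by $\chi(y)\chi(y')$, where $\chi=1$ on $\Omega$ and $\chi$ is supported in the part common to the two spacetimes. This preserves positivity and does not change the kernel near $K\times K$.

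The added term in \eqref{final} is a smooth positive bisolution that vanishes to all orders in $\epsilon$. Thus $\omega_\epsilon$ is a smooth family of Hadamard states with the required Taylor series. By \eqref{affine}, the added term raises $\epsilon T^{ren}$ on $K$ by $\delta(\Theta_\epsilon+\epsilon Y)$. This cancels \eqref{remainder} exactly.
\end{proof}

\subsection{Spherical Symmetry}

The slab had to be thin because null surfaces develop caustics. Radial null surfaces have none away from a center of symmetry, and two partial waves turn out to be enough.

\begin{theorem}\label{spherical}
Suppose that $\Sigma=\mathbb R\times S^2$, and that the classical solution, $\Omega$ and $\omega^{in}_\epsilon$ are invariant under rotations. Then invariant asymptotic solutions exist. For each of them, Theorem \ref{exact} holds with an invariant exact solution and with any $\tau$ such that $[-3\tau,3\tau]\subset[t_-,t_+]$.
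\end{theorem}

\begin{proof}
Use invariant cutoffs, and average the solutions in Lemma \ref{linear} over rotations. All metrics then have the form $g_{ab}\,dq^adq^b+r^2d\Omega_2^2$, where $q^a$ are coordinates on the two-dimensional quotient. It remains to prove Propositions \ref{onto} and \ref{positive} for invariant tensors.

Close up to $S^1\times S^2$ by inserting a long cylinder. The two families of radial optical functions exist for all times. If the cylinder is long enough, condition (ii) holds for a suitable cover of the circle by arcs, even on the slab $|t|\le3\tau$, and light cones do not wrap around the circle. We use bisolutions of the form
\begin{equation}
W=W^{(0)}(q,q')+W^{(1)}(q,q')\cos\gamma .\label{partial}
\end{equation}
Here $\gamma$ is the angle between the two points, and $W^{(l)}$ is a bisolution of $P-l(l+1)/r^2$ on the quotient. The trace of $H$ over the sphere is
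\begin{equation}
H_\angle=\frac2r\,\nabla^ar\,J_a-\frac2{r^2}\,[W^{(1)}].\label{angular}
\end{equation}

Given an invariant triple $(\Phi_*,J_*,H_*)$ satisfying \eqref{identities}, we first choose $[W^{(1)}]$ so that \eqref{angular} holds for $J_*$ and $H_*$. To see that this is possible, apply Lemma \ref{waves} to $P-2/r^2$ and consider
\begin{equation}
a(q')\,w_{\theta(q')}(q)+\int_{s_0}^{\theta(q')}w_s(q)\,\partial_s^2v_s(q')\,ds .
\end{equation}
This is a bisolution. Indeed, $\partial_sv_s=-a$ at $s=\theta$, so two integrations by parts show that it differs from $\int_{s_0}^{\theta(q')}\partial_s^2w_s\,v_s\,ds$ by products of solutions. Its coincidence limit is $af+\int_{s_0}^\theta w_s\,\partial_s^2v_s\,ds$.

After summing over a partition of unity, we obtain a scalar equation of the form \eqref{volterra}. Extend the desired value of $[W^{(1)}]$ to $|t|\le2\tau$ so that it vanishes near $t=-2\tau$. The same Neumann series then solves the equation.

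Next choose $W^{(0)}$ so that \eqref{partial} has the required Cauchy data for $(\Phi,J)$ and the required two-dimensional trace-free part of $H_{ab}$. The two radial null covectors span the cotangent space of the quotient, and their squares span its trace-free tensors. The Appendix and \eqref{ansatz}--\eqref{volterra} therefore apply without other changes.

By \eqref{angular} and the trace relation in \eqref{identities}, $H-H_*$ is now a pointwise linear function of $\Phi-\Phi_*$ and $J-J_*$. The other two relations in \eqref{identities} become homogeneous wave equations for these differences, with zero data. So the differences vanish, and Proposition \ref{onto} holds within the class \eqref{partial}.

Finally, define $Q_n=Q_n^{(0)}+Q_n^{(1)}\cos\gamma$ by using the two-dimensional retarded Green functions in \eqref{bath}. Each is a smooth function times the characteristic function of the past cone, so the proof of Lemma \ref{bathlemma} applies with $\alpha=0$. It bounds each $W^{(l)}$ in terms of the $Q_n^{(l)}$. Since $\cos\gamma$ is a positive kernel on the sphere, it also bounds \eqref{partial} in terms of the $Q_n$. The proofs of Proposition \ref{positive} and Theorem \ref{exact} now go through as written.
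\end{proof}

\section{Connections to Earlier Work}\label{sec:earlier}

\subsection{Unruh Vacuum}

Take $m=\xi=0$ and $\phi_0=0$. Let $g_0$ be the Schwarzschild metric on the union of the exterior, the future horizon and the black hole interior. This region is globally hyperbolic with slices $\mathbb R\times S^2$. The Unruh state on it is stationary, spherically symmetric and Hadamard \cite{DMP}.

Any compact subset $K$ lies in $\mathcal O\cap\{|t|\le\tau\}$ for large enough $\Omega$ and $\tau$. For $\epsilon\le\epsilon_0(K)$, Theorem \ref{spherical} gives exact solutions of \eqref{sce} on $K$ that reduce to Schwarzschild and the Unruh state at $\epsilon=0$. All partial waves are included in $T^{ren}$.

The Misner-Sharp mass $\mathcal M=r(1-\nabla^ar\nabla_ar)/2G_N$ of these solutions obeys
\begin{equation}
\partial_a\mathcal M=4\pi r^2\big(\langle T_{ab}\rangle-g_{ab}\langle T^c{}_c\rangle\big)\nabla^br ,
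\end{equation}
with indices on the quotient. Use ingoing Eddington-Finkelstein coordinates $(v,r)$ of the background. Stationarity and conservation imply that $4\pi r^2(T^{ren})^r{}_v=-L$ is constant in the Unruh state. This constant $L$ is the Hawking luminosity of one species at $\hbar=1$ \cite{Hawking,Candelas}. Thus
\begin{equation}
\partial_v\mathcal M=-N\hbar\,L+O\big((N\hbar)^2\big)
\end{equation}
uniformly on $K$, on both sides of the horizon. The leading term is familiar. Here it is a property of an exact solution with a positive state.

\subsection{Perturbative Schemes}

By Taylor's theorem, the expansion of \cite{LT} truncated at order $n$ differs from an exact solution on $K$ by $O(\epsilon^{n+1})$, in every $C^k$ norm of the metric. The series need not converge for this to hold.

Our solutions are smooth in $\hbar$ at $\hbar=0$, as required of the physical solutions of \cite{JKMS}. Their restrictions to $\Sigma_0\cap K$ are Hadamard initial data that satisfy the semiclassical constraints exactly, with no symmetry. It is conjectured in \cite{JKMS} that, for physical solutions, the second and third time derivatives of the metric are fixed by the remaining data. For the states considered here, Theorem \ref{formal} proves this to all orders in $\hbar$.

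In \cite{delRio} the coincidence limits of the regular part of the two-point function are treated as free data, subject to the analog of \eqref{identities}. Proposition \ref{onto} shows that on a thin slab such data do come from a bisolution. Positivity is a separate requirement, for which Proposition \ref{positive} gives a sufficient condition.

\subsection{Runaway Solutions}

The linearized equations about flat space can have growing solutions \cite{Galanda}, and anomaly-induced models of evaporation can develop singularities far from the black hole \cite{LT26}. Our results make no claim of stability. They show that, for any renormalization constants, initial data with a consistent Taylor series can be adjusted beyond all orders so that no runaway occurs on $K$.

\section{Conclusions}\label{sec:conclusions}

We have shown that the $N\hbar$ expansion of four-dimensional semiclassical gravity exists to all orders and is the asymptotic expansion of exact solutions. Without symmetry the exact solutions last for a time set by the classical geometry. In spherical symmetry they cover any given compact region away from a center, which includes regions of evaporating black holes.

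Several questions remain open. The states \eqref{final} contain a small amount of classical Gaussian noise, and we have not constructed pure ones. For a massless conformally coupled field $T[W]$ is traceless, so the trace of the remainder cannot be absorbed, and only Theorem \ref{formal} applies. We have no estimate of $\epsilon_0(K)$ as $K$ grows, and so cannot follow a black hole until it has lost a finite fraction of its mass. Finally, the Cauchy problem with exactly prescribed data at fixed $\hbar$ is not settled by these methods.

\appendix*
\section{Two Borel Summations}

\emph{Data on the initial slice.} We construct the bisolution used at the start of the proof of Proposition \ref{onto}. Let $\nabla_0$ be the derivative along the unit normal geodesics of $\Sigma_{-\tau}$. Arrange the quantities to be matched in levels. Level $0$ is $\Phi$, level $1$ is $(\nabla_0\Phi,J)$, level $2$ is $(\nabla_0J,H^\circ)$, and level $k\ge3$ is $\nabla_0^{k-2}H^\circ$. Level $k$ involves at most $k$ derivatives of $W$ at the points $(y,y)$, with $y\in\Sigma_{-\tau}$.

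In a local orthonormal frame adapted to the slice, let $\ell=(1,\vec e\,)$ be a null covector, and set
\begin{equation}
p^\pm(z,z')=\frac1{k!}\big(\pm z^0+z'^0+\vec e\cdot(\vec z\,'-\vec z\,)\big)^k .
\end{equation}
These polynomials solve the flat massless wave equation in each argument, and are invariant under simultaneous spatial translations. Given a smooth function $c(y)$ supported in the domain of the frame, take a bisolution whose Cauchy data near the diagonal are
\begin{equation}
(\nabla_0)^i(\nabla'_0)^jW(y,y')=c(y)\,\partial_{z^0}^i\partial_{z'^0}^jp^\pm\Big|_{z=0,\ z'=(0,\exp_y^{-1}y')},\qquad i,j\in\{0,1\}.
\end{equation}
Here $\exp$ is the exponential map of the slice. The lowest-order Taylor polynomial of a bisolution solves the flat massless equations, and is determined by its Cauchy data. Hence the Taylor expansion of $W$ at $(y,y)$ has no terms of degree below $k$, and its term of degree $k$ is $c(y)p^\pm$.

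This bisolution leaves the lower levels unchanged. At level $k$ it contributes $c$ times
\begin{equation}
\begin{array}{ll}
1&(k=0),\\
(1\pm1,\ \ell)&(k=1),\\
\big((1\pm1)\ell,\ \ell\otimes\ell\big)&(k=2),\\
(1\pm1)^{k-2}\,\ell\otimes\ell\qquad&(k\ge3).
\end{array}
\end{equation}
Null covectors span all covectors, and their squares span the trace-free tensors. Using both signs, finitely many $\ell$ and a partition of unity, we can therefore match the levels one after another.

The Cauchy data added at step $k$ vanish on the diagonal to order at least $k-2$. Borel's lemma, with $\epsilon$ as an additional variable, sums them to smooth Cauchy data. The resulting bisolution matches every level.

\emph{Choice of $\delta$.} We need a special case of a lemma of Tougeron \cite{Tougeron}, and include the proof. Let $E=\zeta\mathcal E(\epsilon,0)$. Let $e_n(\epsilon)$ be the maximum over $x$ of its derivatives of order at most $n$ in $(\epsilon,x)$. Since $E$ vanishes to all orders, we can choose $\epsilon_n\downarrow0$, $n\ge1$, such that $e_n(\epsilon)\le\epsilon^{n(n+2)}$ for $\epsilon\le\epsilon_n$. Let $\beta$ rise smoothly from zero to one on $[\frac12,1]$, and for $\epsilon\le\frac12$ set
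\begin{equation}
\delta(\epsilon)=\sum_{n\ge1}\epsilon^n\,\beta(\epsilon/\epsilon_{n+1}).
\end{equation}
Each term vanishes near $\epsilon=0$, and its $k$th derivative is bounded by $c_kn^k\epsilon^{n-k}$. So $\delta$ is smooth and vanishes to all orders at zero, and $0<\delta\le1$ for $\epsilon>0$.

On $[\epsilon_{n+1},\epsilon_n]$ we have $\delta\ge\epsilon^n$, and hence $e_n\le\delta^{n+2}$. Any derivative of $E/\delta$ of order $k\le n$ is bounded there by $c'_ke_n\delta^{-k-1}\le c'_k\delta$. All derivatives of $E/\delta$ thus tend to zero with $\epsilon$, as required.

\end{document}
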